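\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\H{\mathcal H}
\def\K{\mathcal K}
\def\P{\mathcal P}
\def\g{\mathfrak g}
\def\z{\mathfrak z}
\def\e{\epsilon}
\def\Op{\operatorname{Op}}
\def\End{\operatorname{End}}

\begin{document}

\title[Lattice actions with a partially hyperbolic element]
{On rigidity of higher rank lattice actions with one partially hyperbolic element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth volume-preserving actions of a lattice in a higher rank simple Lie group on an arbitrary closed manifold. We show that if a single element is partially hyperbolic, accessible, and center bunched, then the action is smoothly conjugate to an affine action on a bi-homogeneous space. In particular, this holds whenever the action contains an accessible partially hyperbolic diffeomorphism with one-dimensional center. We deduce this from smoothness, modulo a compact group, of the measurable framing given by cocycle superrigidity. We also show that for any ergodic volume-preserving action the noncompact part of this framing is H\"older, with every exponent less than one, on sets of arbitrarily large measure.
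\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and main results}

The Zimmer program asks to what extent volume-preserving actions of higher rank lattices on closed manifolds are algebraic. The blow-up examples of Katok and Lewis \cite{KL} show that some hypothesis is needed, and a natural one is that the action contains an element with some uniform hyperbolicity. In this paper we consider actions with one partially hyperbolic element. We make no assumption on the topology or the dimension of the manifold.

We begin with the algebraic models.

\begin{definition}\label{affine}
Let $\Lambda$ be a cocompact lattice in a connected Lie group $H$. A diffeomorphism $\varphi$ of $H/\Lambda$ is {\em affine} if there is an automorphism $A$ of $H$ such that $\varphi(gp)=A(g)\varphi(p)$ for all $g\in H$ and $p\in H/\Lambda$. If a compact group $K$ of affine diffeomorphisms acts freely, we call $K\backslash H/\Lambda$ a {\em bi-homogeneous space}. An action on it is {\em affine} if each of its elements is induced by an affine diffeomorphism normalizing $K$.
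\end{definition}

Most earlier work concerns actions with an Anosov element. Rigidity of such actions was obtained by Goetze and Spatzier \cite{GS} in the Cartan case and, under a lifting assumption, by Brown, Rodriguez Hertz, and Wang \cite{BRHW} on nilmanifolds. Volume-preserving Anosov actions on arbitrary manifolds are the subject of the recent classification by Lee and Maldonado \cite{LM}. Rodriguez Hertz and Wang \cite{RHW} study ergodic volume-preserving actions in the real-analytic category.

Less is known for smooth actions with a partially hyperbolic element. Their classification is asked for in \cite{LS}, already when the manifold is homogeneous. There Lee and Sandfeldt treat tori and $2$-step nilmanifolds, with one-dimensional center. Lee \cite{Le} treats dominated splittings for lattices in some classical groups, when the manifold has the dimension of the defining representation. On arbitrary manifolds the closest result is that of Damjanovi\'c, Spatzier, Vinhage, and Xu \cite{DSVX}. They classify volume-preserving accessible actions of the ambient Lie group, assuming that a {\em dense set} of elements of a split Cartan subgroup is partially hyperbolic with a common center bundle. One partially hyperbolic element of a lattice does not provide this property for the suspension of the action.

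\begin{assumption}\label{standing}
Throughout, $G$ is the group of real points of a simply connected almost $\R$-simple algebraic group of real rank at least two, and $\Gamma$ is a lattice in $G$, uniform or not. The lattice acts by $C^\infty$ diffeomorphisms on a closed connected manifold $M$ and preserves a smooth volume $\mu$ with $\mu(M)=1$.
\end{assumption}

The basic example is $G=SL(n,\R)$, $n\ge3$. Lattices in any connected linear simple Lie group of higher rank are included by pulling them back under a finite covering.

\begin{theorem}\label{classification}
Suppose that some element of $\Gamma$ acts as an accessible center bunched partially hyperbolic diffeomorphism. Then the action is $C^\infty$ conjugate to an affine action on a bi-homogeneous space.
\end{theorem}

For one-dimensional center no bunching hypothesis is needed.

\begin{corollary}\label{one-dim}
Suppose that some element of $\Gamma$ acts as an accessible partially hyperbolic diffeomorphism with one-dimensional center. Then the action is $C^\infty$ conjugate to an affine action on a bi-homogeneous space.
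\end{corollary}

The hypothesis of Theorem \ref{classification} holds for finite index subgroups of $Sp(2n,\Z)$ acting on Heisenberg nilmanifolds. It also holds for lattices in $SL(3,\R)$ acting by translations on compact quotients of $SL(n,\R)$, $n\ge4$. In these examples the stable bundles of all elements together do not span the tangent bundle, so the actions are not even weakly hyperbolic in the sense of Margulis and Qian \cite{MQ}. The theorem allows trivial center, but we claim no novelty in that case. Accessibility cannot be omitted, since an Anosov action can be multiplied by the trivial action on any manifold. We do not know whether center bunching can be omitted, and we do not treat non-simple $G$.

Theorem \ref{classification} comes from a regularity result for the derivative cocycle. Let $V=\R^d$, where $d=\dim M$. For an ergodic action, Zimmer's cocycle superrigidity theorem \cite{Zi}, in the form \cite[Theorem 1.4]{FM}, gives a representation $\pi:G\to GL(V)$, a compact group $Z\subset GL(V)$ centralizing $\pi(G)$, measurable frames $C(x):V\to T_xM$, and a cocycle $z$ with values in $Z$ such that
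\begin{equation}\label{SR}
D_x\gamma=C(\gamma x)\,\pi(\gamma)\,z(\gamma,x)\,C(x)^{-1}
\quad\text{for all $\gamma\in\Gamma$ and a.e. $x$.}
\end{equation}

\begin{theorem}\label{main}
Under the hypothesis of Theorem \ref{classification}, the conjugacy $C$ is smooth modulo a compact group. That is, after enlarging $Z$ to another compact group centralizing $\pi(G)$, there is a $C^\infty$ principal $Z$-subbundle $\P$ of the frame bundle which contains $C(x)$ for a.e. $x$ and is invariant under the maps
$$\hat\gamma(p)=D\gamma\circ p\circ\pi(\gamma)^{-1},\qquad\gamma\in\Gamma.$$
\end{theorem}

Our starting point is the method of Kalinin and Sadovskaya \cite{KS} for measurable conjugacies between cocycles over partially hyperbolic systems. They use simultaneous returns to a Lusin set to show that a conjugacy respects holonomies almost everywhere, and then obtain continuity from the theorem of Avila, Santamaria, and Viana \cite{ASV}. There are two obstacles to applying this to \eqref{SR}. First, $\pi(\gamma)$ has several Lyapunov exponents, and in that situation a measurable conjugacy can be discontinuous \cite{PW}. Second, the derivative need not be fiber bunched on the stable and unstable bundles, so it has no holonomies to begin with.

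We overcome the first obstacle by a result of independent interest, Theorem \ref{lusin}, which needs no uniform hyperbolicity. It says that on Lusin sets the noncompact part of $C$ is H\"older with every exponent less than one. Together with center bunching, this makes the return argument work on the center bundle. An estimate of high frequencies then shows that the noncompact part is smooth. This produces the missing holonomies, and a second use of the return argument handles the compact part.

Recovering the superrigidity framing from translates of an invariant splitting goes back to \cite{KLZ,FL}, see also \cite{Le}. Zariski density was used to obtain smoothness from translates of a foliation in \cite{GHS}, and the results of \cite{ASV} were combined with superrigidity in \cite{DSVX}. We also use classical tools: Brin's H\"older estimate for invariant distributions \cite{Br}, finite differences in the manner of Fr\'echet and Marchaud, and Bony's decomposition of products \cite{Bo}.

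Section \ref{prelim} contains the background and two algebraic lemmas. Theorem \ref{lusin} is stated and proved in Section \ref{holder}. We prove Theorem \ref{main} in Section \ref{proof main}, and obtain Theorem \ref{classification} and Corollary \ref{one-dim} from it in Section \ref{proof class}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{prelim}

The letter $c$ denotes positive constants which may change from line to line. Tensors at nearby points are compared in the charts of a fixed finite atlas.

\subsection{Partially hyperbolic diffeomorphisms}
We call $f$ {\em partially hyperbolic} if it preserves a continuous splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$ nonzero, such that for some Riemannian metric and some continuous positive functions $\nu<1<\hat\nu$, $\beta$, $\hat\beta$, unit vectors in the three bundles satisfy
$$\|Df\,v^s\|<\nu<\beta<\|Df\,v^c\|<\hat\beta<\hat\nu<\|Df\,v^u\|.$$
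It is {\em center bunched} if the functions can be chosen with $\hat\beta/\beta<\min\{\nu^{-1},\hat\nu\}$. It is {\em accessible} if any two points are joined by a path made of finitely many arcs in leaves of the stable and unstable foliations $W^s$ and $W^u$.

The three bundles are H\"older continuous. By the section theorem \cite{HPS}, $E^s$ and $E^{cs}=E^s\oplus E^c$ are uniformly Lipschitz along $W^s$, and similarly along $W^u$. A volume-preserving, accessible, center bunched $C^2$ diffeomorphism is ergodic \cite{BW}.

\subsection{Holonomies and simultaneous returns}\label{hol}
In this subsection $f$ is volume-preserving, accessible, and center bunched. For $y\in W^s_{\rm loc}(x)$ choose linear maps $I_{x,y}:T_xM\to T_yM$ which depend continuously on $(x,y)$, are $O(d(x,y))$-close to the identity, and preserve the flag $E^s\subset E^{cs}$. We identify $E^c$ with $E^{cs}/E^s$. On this quotient $Df$ is Lipschitz along $W^s$, and center bunching is the corresponding fiber bunching condition. Hence the usual telescoping argument, see \cite[Proposition 2.3]{KS}, gives the {\em stable holonomies}
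$$\H_{x,y}=\lim_{n\to\infty}(D_yf^n)^{-1}I_{f^nx,f^ny}\,D_xf^n:\;E^c_x\to E^c_y,\qquad y\in W^s(x).$$
They satisfy $\H_{y,w}\H_{x,y}=\H_{x,w}$ and $Df\circ\H_{x,y}=\H_{fx,fy}\circ Df$. On local leaves they are continuous in $(x,y)$ and $\H_{x,y}=I_{x,y}+O(d(x,y))$. Unstable holonomies are defined using $f^{-1}$. We need the following case of \cite[Theorem D]{ASV}.

\begin{theorem}\label{ASV}
Suppose that a measurable section of a tensor bundle of $E^c$ is invariant under the stable and unstable holonomies between points of a set of full measure. Then it coincides a.e. with a continuous section invariant under all the holonomies.
\end{theorem}

If $\mu(S)>1/2$, the ergodic theorem gives an invariant set $Y$ of full measure such that any $x,y\in Y$ have infinitely many positive and infinitely many negative {\em simultaneous returns}, that is, times $n$ with $f^nx,f^ny\in S$. The next lemma is the form of the argument in \cite[Theorem 4.1]{KS} that we will use.

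\begin{lemma}\label{isometry}
Let $\K$ be a continuous linear cocycle over $f$ on a vector bundle $\mathcal E$ which preserves a measurable Riemannian metric $\sigma$. There is a set $Y$ of full measure with the following property. Let $x,y\in Y$ and let $P:\mathcal E_x\to\mathcal E_y$ be a linear isomorphism. Suppose that, as $n\to\infty$ or as $n\to-\infty$, we have $d(f^nx,f^ny)\to0$ and $P_n=\K^n_yP(\K^n_x)^{-1}$ tends to the identity in local trivializations. Then $P$ is a $\sigma$-isometry.
\end{lemma}

\begin{proof}
Let $S$ be a compact set with $\mu(S)>1/2$ on which $\sigma$ is continuous. Take $Y$ as above and such that $\sigma$ is invariant over $Y$. The $\sigma$-norms of $P_n$ and $P_n^{-1}$ do not depend on $n$, and they tend to $1$ along simultaneous returns.
\end{proof}

\subsection{The superrigidity framing}\label{framing}
Suppose that the action is ergodic, so that \eqref{SR} holds. Let $\gamma_0\in\Gamma$ act as a diffeomorphism $f$, and let $\exp a$, $a\in\g$, be the hyperbolic part of $\gamma_0$ in its Jordan decomposition. We assume that $d\pi(a)\ne0$. This is automatic if $f$ is partially hyperbolic.

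Take a Cartan decomposition $\g=\mathfrak k\oplus\mathfrak p$ with $a\in\mathfrak p$, and an inner product on $V$ for which $d\pi(\mathfrak k)$ is skew and $d\pi(\mathfrak p)$ is symmetric. Averaging over $Z$, we make it $Z$-invariant. We then enlarge $Z$ to the group of all orthogonal maps commuting with $\pi(G)$. The eigenspaces $V_\lambda$ of $d\pi(a)$ satisfy
\begin{equation}\label{rates}
\|\pi(\gamma_0)^n|_{V_\lambda}\|\le c\,(1+|n|)^d\,e^{\lambda n},\qquad n\in\Z.
\end{equation}
We denote by
$$Q,\qquad R_+,\qquad R_-=1-Q$$
the orthogonal projections onto the sums of the $V_\lambda$ with $\lambda>0$, with $\lambda\ge0$, and with $\lambda\le0$, respectively. They are polynomials in $\pi(\gamma_0)$.

Let $\B\subset\End V$ be the linear span of $\pi(G)$. It is an algebra closed under transposition. We write $b^g=\pi(g)\,b\,\pi(g)^{-1}$. The frames $C$ define two objects that do not change when $C$ is multiplied by $Z$. These are the homomorphisms
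$$\rho_x:\B\to\End T_xM,\qquad\rho_x(b)=C(x)\,b\,C(x)^{-1},$$
which we regard as the noncompact part of $C$, and the measurable Riemannian metric $\sigma$ for which each $C(x)$ is an isometry. By \eqref{SR},
\begin{equation}\label{equiv}
D_x\gamma\circ\rho_x(b)=\rho_{\gamma x}(b^\gamma)\circ D_x\gamma,
\end{equation}
and the cocycle
\begin{equation}\label{K}
\K(\gamma,x)=\rho_{\gamma x}(\pi(\gamma))^{-1}D_x\gamma=C(\gamma x)\,z(\gamma,x)\,C(x)^{-1}
\end{equation}
preserves $\sigma$ and intertwines $\rho_x(b)$ with $\rho_{\gamma x}(b)$ for each $b$.

\begin{lemma}\label{tail}
There is $\kappa>0$ such that $\mu\{\max(\|C\|,\|C^{-1}\|)>t\}=O(t^{-\kappa})$.
\end{lemma}

\begin{proof}
By property (T) and ergodicity, there are a finite set $\Sigma\subset\Gamma$ and $\delta>0$ such that each set $A$ with $\mu(A)\le1/2$ satisfies $\mu(A\cup\gamma A)\ge(1+\delta)\mu(A)$ for some $\gamma\in\Sigma$. By \eqref{SR}, elements of $\Sigma$ change $\phi=\log\max(\|C\|,\|C^{-1}\|)$ by at most a constant $c$. Hence $\mu\{\phi>t\}\ge(1+\delta)\,\mu\{\phi>t+c\}$ for all large $t$.
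\end{proof}

In particular, $\phi(f^nx)/n\to0$ a.e., and so $C(x)V_\lambda$ is the Lyapunov subspace of $f$ with exponent $\lambda$.

\subsection{Conjugates of the spectral projections}
Let $u_j$ be a basis of $\B$ with $\operatorname{tr}(u_iu_j^T)=\delta_{ij}$. Thus $u_j$ and $u_j^T$ are dual bases for the trace form. It follows that the tensor $\sum u_j\otimes u_j^T$ is invariant under conjugation by $\pi(G)$, and that
\begin{equation}\label{casimir}
\sum_j bu_j\otimes u_j^T=\sum_j u_j\otimes u_j^Tb\qquad\text{for all }b\in\B.
\end{equation}

\begin{lemma}\label{algebra}
{\rm(i)} For $R=R_+$ and $R=R_-$, the element $\zeta_R=\sum u_jRu_j^T$ is central and invertible in $\B$.

{\rm(ii)} The conjugates $Q^g$, $g\in G$, generate $\B$ as a unital algebra.
\end{lemma}

\begin{proof}
(i) Centrality follows from \eqref{casimir}. If $\zeta_Rv=0$, then $\sum|Ru_j^Tv|^2=0$, so $R$ vanishes on the submodule $\B v$. But $d\pi(a)$ has trace zero on every submodule, so on a nonzero one it has an eigenvalue $\ge0$ and an eigenvalue $\le0$. Hence $v=0$.

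(ii) The unital algebra $\A\subset\B$ generated by the $Q^g$ is closed under transposition, hence semisimple, and it is normalized by $\pi(G)$. Its derivations are inner. Therefore $d\pi=p+q$, where $p$ and $q$ are representations of $\g$, with $p(\g)\subset[\A,\A]$ and $q(\g)$ commuting with $\A$. It suffices to show that $q=0$.

Otherwise, take a subspace $W\subset V$ which is irreducible for the action $(p,q)$ of $\g\oplus\g$ and on which $q\ne0$. As a $q$-module, $W$ is isotypic and faithful. Let $\mathsf M$ and $\mathsf N$ be the spectra of $p(a)$ and $q(a)$ on $W$, and let $m>0$ be the spectral radius of $\operatorname{ad}a$. Faithfulness gives $\max\mathsf N-\min\mathsf N\ge m$.

Consider an irreducible $q$-submodule of $W$ on which $p(a)$ equals $\xi\in\mathsf M$. The projection $Q$ is a polynomial in $p(a)+q(a)$, so it preserves this submodule. It also commutes with $q$, so it equals $0$ or $1$ there. Thus the set $\xi+\mathsf N$ lies either in $(-\infty,0]$ or in $(0,\infty)$. Both cases occur, since $d\pi(a)|_W$ is nonzero and has trace zero. So there are consecutive elements $\xi_1<\xi_2$ of $\mathsf M$ with
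$$\xi_1+\max\mathsf N\le0<\xi_2+\min\mathsf N.$$
Then $\xi_2-\xi_1>m$. Hence the sum of the eigenspaces of $p(a)$ in $W$ with eigenvalues at least $\xi_2$ is invariant under both $p$ and $q$. This contradicts irreducibility.
\end{proof}

\begin{lemma}\label{generic}
Let $k=\dim\B$. There is a set $F\subset\Gamma$ of $3k$ elements such that for every $F'\subset F$ with at least $k$ elements, the projections $Q^\eta$, $\eta\in F'$, generate $\B$ as a unital algebra, and
$$\sum_{\eta\in F'}R_+^\eta\,\B=\sum_{\eta\in F'}R_-^\eta\,\B=\B.$$
\end{lemma}

\begin{proof}
By Lemma \ref{algebra}, no proper unital subalgebra contains all $Q^g$. Also, no proper right ideal contains all $R_+^g$ or all $R_-^g$, since $\sum_gR_\pm^g\B=\B R_\pm\B=\B$. We choose the elements of $F$ one at a time. Whenever a subset of the previous elements generates a proper subalgebra, or a proper right ideal of either kind, we require that the corresponding new projection lie outside it. These are finitely many nonempty Zariski open conditions, and $\Gamma$ is Zariski dense by the Borel density theorem. Along any subset of $F$, the three dimensions now increase strictly until they reach $k$.
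\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{H\"older regularity on sets of large measure}\label{holder}

In this section we do not assume partial hyperbolicity.

\begin{theorem}\label{lusin}
Suppose that the action in Assumption \ref{standing} is ergodic. Then for every $s<1$ there are sets of measure arbitrarily close to $1$ on which $\rho$ is bounded and $s$-H\"older.
\end{theorem}

\begin{proof}
There is nothing to prove if $\pi$ is trivial. Otherwise we take $\gamma_0\in\Gamma$ with $a\ne0$, for example an $\R$-regular element, and use the notation of Section \ref{prelim}.

We call a family of sets $S_h$, $0<h<1$, {\em large} if $\mu(M\setminus S_h)=O(h^\kappa)$ for some $\kappa>0$. This property is preserved by finite intersections, by replacing $h$ with a positive power of $h$, and by applying to $S_h$ an element of $\Gamma$ that may depend on $h$. For a quantity $X$ depending on $h$ and on a bounded number of points, we write $X\preceq h^t$ if the following holds: for each $\e>0$ there is a large family such that $X\le h^{t-\e}$ whenever $h$ is small and the points lie in $S_h$. Any bounded number of such estimates can be composed. Lemma \ref{tail} gives $\|C^{\pm1}\|\preceq1$ and $\|\rho\|\preceq1$.

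We say that $\rho$ is {\em $s$-regular} if $\|\rho_x-\rho_y\|\preceq h^s$ for $d(x,y)\le h$. For $s\le1$ this does not depend on the charts, and the set of such $s$ is closed under increasing limits. It suffices to prove that $\rho$ is $1$-regular, since the sets $\bigcap_{j\ge j_0}S_{2^{-j}}$ then have the required properties. We show that $\rho$ is $s$-regular for some $s>0$, and that any $s\in(0,1)$ can be improved.

\vskip.1cm
{\bf Step 1. A dynamical estimate.}
We write $Q_x=\rho_x(Q)$ and denote by $\chi$ the least positive $\lambda$. Let $d(x,y)\preceq h$ and $n=\lfloor\tau\log(1/h)\rfloor$, where $\tau>0$ will be chosen later. Put
$$x'=f^{-n}x,\qquad y'=f^{-n}y,\qquad A=D_{x'}f^n,\qquad B=D_{y'}f^n.$$
The $C^2$ norms of $f^{\pm n}$ grow at most exponentially. So there is $L$ such that, for $L\tau\le1/2$, the points $x'$ and $y'$ lie in one chart and
\begin{equation}\label{nonlinear}
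\begin{gathered}
\|A^{-1}\|\preceq h^{-L\tau},\qquad\|B-A\|\preceq h^{1-L\tau},\\
|y'-x'-A^{-1}(y-x)|\preceq h^{2-L\tau}.
\end{gathered}
\end{equation}
By \eqref{SR} and \eqref{rates},
\begin{equation}\label{linear}
\|A(1-Q_{x'})\|\preceq1,\qquad\|Q_{y'}B^{-1}\|\preceq h^{\chi\tau},\qquad\|A^{-1}\rho_x(R_+)\|\preceq1.
\end{equation}
Invariance of $\rho(Q)$ gives the identity
$$(1-Q_x)Q_y=A(1-Q_{x'})(Q_{y'}-Q_{x'})Q_{y'}B^{-1}+(1-Q_x)(B-A)Q_{y'}B^{-1}.$$
This proves the first of the estimates below. The second is obtained in the same way using $f^{-1}$.
\begin{equation}\label{dyn}
\begin{aligned}
\|(1-Q_x)Q_y\|&\preceq h^{\chi\tau}\,\|Q_{f^{-n}y}-Q_{f^{-n}x}\|+h^{1-L\tau},\\
\|Q_x(1-Q_y)\|&\preceq h^{\chi\tau}\,\|Q_{f^{n}y}-Q_{f^{n}x}\|+h^{1-L\tau}.
\end{aligned}
\end{equation}
All of this also holds for $Q^\eta$, $R_\pm^\eta$, and $\eta f\eta^{-1}$, where $\eta\in F$, and we may use the same $L$.

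Since $Q_y-Q_x=(1-Q_x)Q_y-Q_x(1-Q_y)$, taking $L\tau=1/2$ shows that each $\rho(Q^\eta)$ is $s$-regular for some $s>0$. These projections generate $\B$, so $\rho$ is $s$-regular.

\vskip.1cm
{\bf Step 2. Differences of high order.}
Suppose now that $\rho$ is $s$-regular with $0<s<1$. Set
$$L\tau=\tfrac12\min\{s,1-s\},\qquad t=\min\{s+\chi\tau,\;3s/2,\;(1+s)/2\}>s.$$
We work in a compact part of a chart and write $T_v\phi(x)=\phi(x+v)$ and $\Delta_v=T_v-1$. Consider the following statement.

\vskip.1cm
$(\mathrm D_j)$ For each $\e>0$ there is $\kappa>0$ such that, uniformly in $|w|\le h$, the set of $x$ with $\|\Delta_w^j\rho(x)\|>h^{t-\e}$ has measure $O(h^\kappa)$.
\vskip.1cm

We prove $(\mathrm D_{4k})$. Divide the chart into cubes of side $h^{1/2}$, and discard those that do not meet the relevant large set. In each remaining cube choose a point of that set, and let $\bar\rho$ be the value of $\rho$ there. Then $\|\rho_y-\bar\rho\|\preceq h^{s/2}$ for $y$ within distance $h^{1/2}$ of the cube.

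Fix a cube. We call a vector $v$ with $|v|\preceq h$ an {\em $(\eta,\pm)$-step} if it lies in the image of $\bar\rho(R^\eta_\pm)$. For an $(\eta,+)$-step we have $|(1-\rho_y(R_+^\eta))v|\preceq h^{1+s/2}$. By \eqref{nonlinear} and \eqref{linear}, the images of $y$ and $y+v$ under $\eta f^{-n}\eta^{-1}$ are then at distance $\preceq h$. So \eqref{dyn} and $s$-regularity give
$$\|(1-\rho_y(Q^\eta))\,\Delta_v\rho(Q^\eta)(y)\|\preceq h^t.$$
Replacing $\rho_y$ by $\bar\rho$ in the first factor adds an error $\preceq h^{3s/2}$. Arguing in the same way with $f^{-1}$, we obtain
$$\|(1-\bar\rho(Q^\eta))\,\Delta_v\rho(Q^\eta)\|\preceq h^t\quad\text{and}\quad\|\bar\rho(Q^\eta)\,\Delta_{v'}\rho(Q^\eta)\|\preceq h^t$$
for every $(\eta,+)$-step $v$ and every $(\eta,-)$-step $v'$.

Let $\mathcal D$ be a product of $4k$ differences with steps $\preceq h$. Differences commute. So if the steps include an $(\eta,+)$-step and an $(\eta,-)$-step, then $\|\mathcal D\rho(Q^\eta)\|\preceq h^t$. Moreover, $\mathcal D$ annihilates constants, and hence $s$-regularity gives
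$$\|\mathcal D\rho(bb')-(\mathcal D\rho(b))\,\rho(b')-\rho(b)\,\mathcal D\rho(b')\|\preceq h^{2s}.$$
By Lemma \ref{generic}, it follows that $\|\mathcal D\rho\|\preceq h^t$ as soon as $\mathcal D$ contains steps of both signs for $k$ different indices $\eta$.

For $F'\subset F$ with $|F'|\ge k$ and for either sign, Lemma \ref{generic} gives $1=\sum_{\eta\in F'}R^\eta_\pm b_\eta$ with $b_\eta\in\B$. Thus $w$ is the sum of the $(\eta,\pm)$-steps $v_\eta=\bar\rho(R^\eta_\pm b_\eta)w$. By telescoping, $\Delta_w$ is a sum of the operators $\Delta_{v_\eta}$ composed with translations.

We expand the first $2k$ factors of $\Delta_w^{4k}$ successively in this way, with the sign $+$. Each time we take for $F'$ the indices not yet used in the term being expanded. We then do the same for the remaining $2k$ factors with the sign $-$, starting again from all of $F$. Every resulting term has $+$ steps for $2k$ indices and $-$ steps for $2k$ indices. As $|F|=3k$, at least $k$ indices occur with both signs. Hence $\|\Delta_w^{4k}\rho(x)\|\preceq h^t$, provided that a bounded number of points $x+u$ lie in a large set. Here $|u|\preceq h$, and $u$ depends only on $w$ and on the cube containing $x$. The maps $x\mapsto x+u$ are piecewise translations of bounded multiplicity. So the exceptional set has measure $O(h^\kappa)$, which proves $(\mathrm D_{4k})$.

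\vskip.1cm
{\bf Step 3. Lowering the order.}
We show that $(\mathrm D_{j+1})$ implies $(\mathrm D_j)$ for $j\ge1$. Let $q$ be the polynomial with $(1+T)^j=2^j+(T-1)q(T)$. Then $\Delta^j_{2w}=2^j\Delta_w^j+q(T_w)\Delta_w^{j+1}$, and so
$$\Delta_w^j=2^{-jN}\Delta^j_{2^Nw}-\sum_{i=0}^{N-1}2^{-j(i+1)}\,q(T_{2^iw})\,\Delta^{j+1}_{2^iw}.$$
Take $2^N$ comparable to $h^{-1/2}$ and apply this identity to $\rho$. By $s$-regularity, the first term is $\preceq2^{-N}(2^Nh)^s\preceq h^t$. By $(\mathrm D_{j+1})$, the $i$-th term of the sum is $O(2^{-i}(2^ih)^{t-\e})=O(h^{t-\e})$ outside a set of measure $O(h^{\kappa/2})$. Since $N=O(\log(1/h))$, we get $(\mathrm D_j)$.

Thus $(\mathrm D_1)$ holds, and we apply it with $2h$ in place of $h$. By the Fubini theorem and the Chebyshev inequality, all $x$ in a large family of sets satisfy $\|\rho_p-\rho_x\|\le(2h)^{t-\e}$ for all $p\in B(x,2h)$ outside a subset of relative measure $2^{-d-2}$. Two such points at distance at most $h$ have a common $p$. So $\rho$ is $t$-regular, which completes the proof.
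\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{main}}\label{proof main}

From now on $\gamma_0$ acts as an accessible center bunched partially hyperbolic diffeomorphism $f$. Then $f$, and hence the action, is ergodic. By domination, each Lyapunov subspace $C(x)V_\lambda$ lies in one of $E^s$, $E^c$, $E^u$. Thus $E^c_x=C(x)V^c$ for a fixed sum $V^c$ of spaces $V_\lambda$.

\subsection{Continuity on the center bundle}

\begin{proposition}\label{center}
The Lyapunov subspaces with negative, zero, and positive exponents sum a.e. to continuous invariant bundles $E^-$, $E^0$, $E^+$. There is $\chi>0$ such that for all $n\ge1$
\begin{equation}\label{neutral}
\|Df^n|_{E^-}\|+\|Df^{-n}|_{E^+}\|\le c\,e^{-\chi n},\qquad\|Df^{\pm n}|_{E^0}\|\le c\,n^d.
\end{equation}
Moreover, $\rho$ coincides a.e. with a H\"older continuous family of homomorphisms.
\end{proposition}

\begin{proof}
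Let $\Pi_x$ be the restriction of $\rho_x(\pi(\gamma_0))$ to $E^c_x$. By \eqref{equiv}, it is an $f$-invariant measurable section of $\End E^c$. We first show that it is invariant under the holonomies.

By center bunching, there is $s<1$ such that $\nu^s\hat\beta/\beta<1$ and $\hat\nu^{-s}\hat\beta/\beta<1$. By Theorem \ref{lusin}, $\rho$ is bounded and $s$-H\"older on a set $S$ with $\mu(S)>1/2$. Let $Y$ be the corresponding set from Section \ref{hol}, chosen so that the above a.e. identities hold on it. For $x,y\in Y$ with $y\in W^s(x)$, put
$$\mathsf D_n=\Pi_{f^ny}-\H_{f^nx,f^ny}\,\Pi_{f^nx}\,\H_{f^nx,f^ny}^{-1}.$$
The map $\rho(\pi(\gamma_0))$ preserves the flag $E^s\subset E^{cs}$ and induces $\Pi$ on the quotient. Also, $\H=I+O(d)$ on this quotient. Hence at large simultaneous returns to $S$ we have $\|\mathsf D_n\|\le c\,d(f^nx,f^ny)^s$. Since $\mathsf D_0=(D_yf^n)^{-1}\,\mathsf D_n\,D_yf^n$ on $E^c_y$, at these times
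$$\|\mathsf D_0\|\le c\prod_{i=0}^{n-1}\big(\nu^s\hat\beta/\beta\big)(f^iy)\longrightarrow0.$$
So $\mathsf D_0=0$. The unstable holonomies are treated in the same way. By Theorem \ref{ASV}, we may assume that $\Pi$ is continuous and holonomy invariant. The spectral projections are fixed polynomials in $\Pi$, so the Lyapunov splitting of $E^c$ is continuous.

The cocycle $\K_x=\Pi_{fx}^{-1}D_xf$ on $E^c$ is now continuous, and it preserves $\sigma|_{E^c}$ by \eqref{K}. The holonomies are equivariant under both $Df$ and $\Pi$, hence under $\K$. Lemma \ref{isometry} shows that they are $\sigma$-isometries between points of a set of full measure. By Theorem \ref{ASV}, $\sigma|_{E^c}$ coincides a.e. with a continuous holonomy invariant quadratic form. By accessibility this form is positive definite everywhere. Therefore $C(x)|_{V^c}$ and its inverse are essentially bounded.

By \eqref{SR} and continuity, $Df$ satisfies the bounds \eqref{rates} at every point on each Lyapunov subbundle of $E^c$. We add those with negative exponents to $E^s$ and those with positive exponents to $E^u$. This gives $E^-$, $E^0$, $E^+$ and the estimates \eqref{neutral}.

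This splitting is partially hyperbolic, and so it is H\"older. Thus $\rho(Q)$ is H\"older, and by \eqref{equiv} so is each $\rho(Q^\eta)$. By Lemma \ref{generic}, $\rho$ is H\"older. The homomorphism property and \eqref{equiv} extend to all points by continuity.
\end{proof}

\subsection{Smoothness of the noncompact part}
We recall some standard semiclassical calculus for sections of $\End TM$, see \cite[Chapter 14]{Zw}. All norms of sections in this subsection are $L^2$ norms unless indicated otherwise. Let $\mathsf P_h$ be the spectral projection of $(\nabla^*\nabla)^{1/2}$ to the interval $[h^{-1},2h^{-1})$, for a smooth metric connection $\nabla$. For $s>0$, the Besov space $B^s=B^s_{2,\infty}$ consists of the $L^2$ sections with $\|\mathsf P_hu\|=O(h^s)$. We have $C^\alpha\subset B^\alpha$ and $\bigcap_sB^s=C^\infty$.

For $\psi\in C_c^\infty(T^*M\setminus0)$ with $0\le\psi\le1$, let $\Op_h(\psi)$ be a quantization of the scalar symbol $\psi$. For $u\in B^s$ and small $h$, the following hold up to errors $O(h^{s+1})$ whose constants may depend on all the data.

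\begin{itemize}
\item[(S1)] If $\psi$ is supported in $1/r\le|\xi|\le r'$, where $r,r'\ge2$, then
$$\|\Op_h(\psi)u\|\le c\log(rr')\sup_{h'\le2rh}\|\mathsf P_{h'}u\|,$$
with an absolute constant $c$.
\item[(S2)] If $\sum\psi_i=1$ near $\{1\le|\xi|\le2\}$, then $\|\mathsf P_hu\|\le\sum\|\Op_h(\psi_i)u\|$.
\item[(S3)] For a diffeomorphism $\varphi$ with cotangent lift $\tilde\varphi$, we have
$$\Op_h(\psi)\,\varphi_*u=\varphi_*\Op_h(\psi\circ\tilde\varphi)u.$$
\end{itemize}

We also need a Leibniz rule.

\begin{lemma}\label{leibniz}
Let $0<\alpha<1$, let $u,v\in B^s\cap C^\alpha$, and let $A=\Op_h(\psi)$. Then
$$\|A(uv)-u\,Av-(Au)\,v\|=O(h^{s+\alpha}).$$
\end{lemma}

\begin{proof}
After localizing, we may work in $\R^d$ with compactly supported $u,v$ and with the standard quantization. Write $u=u_0+u_1$, where $u_0$ is a smooth Fourier truncation of $u$ to frequencies at most $\delta/h$, and split $v$ in the same way. Then
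$$\|u_1\|=O(h^s),\qquad\|u_1\|_\infty=O(h^\alpha),\qquad\|\nabla u_0\|_\infty=O(h^{\alpha-1}),$$
and likewise for $v$. If $\delta$ is small, then $A$ annihilates $u_0$, $v_0$, and $u_0v_0$. Also, $A(u_1v_1)=O(h^{s+\alpha})$. By the Schur test, the commutator of $A$ with multiplication by $u_0$ has norm $O(h\|\nabla u_0\|_\infty)=O(h^\alpha)$. Hence
$$A(u_0v_1)=u_0Av+O(h^{s+\alpha})=u\,Av+O(h^{s+\alpha}).$$
In the same way, $A(u_1v_0)=(Au)v+O(h^{s+\alpha})$.
\end{proof}

\begin{proposition}\label{smooth rho}
The family $\rho$ is $C^\infty$.
\end{proposition}

\begin{proof}
Fix $\alpha\in(0,1)$ with $\rho\in C^\alpha$. It suffices to show that $\rho\in B^s$ implies $\rho\in B^{s+\alpha}$. Let
$$m(h)=\sup_{h'\le h}\|\mathsf P_{h'}\rho\|,$$
where we take the maximum over a basis of $\B$. In this proof the constants $c$ do not depend on $n$, while the terms $O(\cdot)$ may depend on it.

Suppose first that no covector in the support of $\psi$ vanishes on $E^0\oplus E^+$ or on $E^-\oplus E^0$. Put $u=\rho(Q)$ and $w=\Op_h(\psi)u$. Lemma \ref{leibniz}, applied to $u^2=u$, gives $w=uw+wu+O(h^{s+\alpha})$. Therefore
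\begin{equation}\label{offdiag}
w=(1-u)wu+uw(1-u)+O(h^{s+\alpha}).
\end{equation}
Since $f^n_*u=u$, property (S3) yields
$$(1-u)wu=f^n_*\big[(1-u)\,w_n\,u\big]+O(h^{s+1}),\qquad w_n=\Op_h(\psi\circ\tilde f^n)u.$$
The section in brackets takes values in $\operatorname{Hom}(E^+,E^-\oplus E^0)$. By \eqref{neutral} and invariance of $\mu$, the map $f^n_*$ multiplies its norm by at most $c\,n^de^{-\chi n}$.

The support of $\psi\circ\tilde f^n$ consists of the covectors $\xi\circ Df^n$ with $\xi\in\operatorname{supp}\psi$. For each such $\xi$ there is a unit vector $v\in E^0\oplus E^+$ on which $|\xi(v)|$ is bounded below. Since $|Df^{-n}v|\le c\,n^d$, we get
$$(c\,n^d)^{-1}\le|\xi\circ Df^n|\le c\,e^{cn}.$$
By (S1), $\|w_n\|\le c\,n\,m(c\,n^dh)+O(h^{s+1})$.

The second term in \eqref{offdiag} is estimated in the same way using $f^{-n}$. This map contracts $\operatorname{Hom}(E^-\oplus E^0,E^+)$, and now we use that $\xi$ does not vanish on $E^-\oplus E^0$. We conclude that for $b=Q$
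\begin{equation}\label{LY}
\|\Op_h(\psi)\rho(b)\|\le c\,n^{d+1}e^{-\chi n}\,m(c\,n^dh)+O(h^{s+\alpha}).
\end{equation}
The same argument for $\eta f\eta^{-1}$ gives \eqref{LY} for $b=Q^\eta$, provided that no covector in the support of $\psi$ vanishes on the image of $\rho(R_+^\eta)$ or on the image of $\rho(R_-^\eta)$.

Now let $\xi\in T^*_xM$ be any nonzero covector. By Lemma \ref{generic}, the images of any $k$ of the projections $\rho_x(R_+^\eta)$, $\eta\in F$, span $T_xM$. So $\xi$ vanishes on fewer than $k$ of them. The same is true for $R_-$. Hence there are $k$ indices $\eta$ such that \eqref{LY} holds for $b=Q^\eta$ and for all $\psi$ supported in a small neighborhood of $(x,\xi)$. These $Q^\eta$ generate $\B$. By Lemma \ref{leibniz}, \eqref{LY} then holds for all $b$ in a basis of $\B$.

Taking a finite partition of unity and using (S2), we obtain
$$m(h)\le c\,n^{d+1}e^{-\chi n}\,m(c\,n^dh)+O(h^{s+\alpha}).$$
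Fix $n$ so large that $T=c\,n^d>1$ and $c\,n^{d+1}e^{-\chi n}\,T^{s+\alpha}\le1/2$. Then $\phi(h)=h^{-s-\alpha}m(h)$ satisfies $\phi(h)\le\frac12\phi(Th)+O(1)$ for small $h$. Since $m$ is bounded, iterating this inequality shows that $\phi$ is bounded. Thus $\rho\in B^{s+\alpha}$.
\end{proof}

\subsection{Smoothness of the metric}
The bundles $E^\pm$ and the cocycle $\K$ in \eqref{K} are now smooth. We use $\rho$ to construct a substitute for holonomies on the whole tangent bundle.

\begin{proposition}\label{smooth metric}
The metric $\sigma$ coincides a.e. with a $C^\infty$ Riemannian metric.
\end{proposition}

\begin{proof}
Let $R$ be $R_-$ or $R_+$, so that $\ker\rho(R)$ is $E^+$ or $E^-$ respectively. For vector fields $X$ in $\ker\rho(R)$ and $U$ in $\operatorname{im}\rho(R)$, the formula $\nabla'_XU=\rho(R)[X,U]$ defines the Bott partial connection. It is smooth and $f$-invariant. For an arbitrary vector field $U$, put
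$$\nabla_XU=\sum_j\rho(\zeta_R^{-1}u_jR)\,\nabla'_X\big(\rho(Ru_j^T)\,U\big).$$
Since $\sum\zeta_R^{-1}u_jRu_j^T=1$, this is a smooth partial connection on $TM$ along $\ker\rho(R)$. It commutes with each $\rho(b)$ by \eqref{casimir} and centrality of $\zeta_R$. It is $f$-invariant by \eqref{equiv}, because conjugation by $\pi(\gamma_0)$ fixes $R$, $\zeta_R$, and $\sum u_j\otimes u_j^T$. Hence its parallel transport is equivariant under the cocycle $\K(\gamma_0,\cdot)$.

Curves tangent to $E^+$ are contracted by $f^{-n}$, and curves tangent to $E^-$ are contracted by $f^n$. So Lemma \ref{isometry} gives a set $Y$ of full measure such that parallel transport along any curve of either kind with endpoints in $Y$ is a $\sigma$-isometry.

Choose finitely many smooth vector fields spanning $E^+$ and finitely many spanning $E^-$. For a finite word $X_1,\dots,X_N$ in these fields, with flows $\varphi_i^t$, let
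$$\Phi_x(t_1,\dots,t_N)=\varphi_N^{t_N}\circ\dots\circ\varphi_1^{t_1}(x).$$
By the Fubini theorem, we can fix $x\in Y$ such that, for every word and a.e. $t$, all corners of the corresponding path lie in $Y$. Then for a.e. $t$ the metric $\sigma$ at $\Phi_x(t)$ is the parallel transport of $\sigma_x$ along this path. The latter depends smoothly on $t$.

The bundles $E^+$ and $E^-$ are tangent to foliations whose leaves contain those of $W^u$ and $W^s$. By accessibility, the flows of our fields have a single orbit. By Sussmann's orbit theorem \cite{Su}, for each $y\in M$ there are a word and a parameter $t_0$ such that $\Phi_x(t_0)=y$ and $\Phi_x$ is a submersion at $t_0$. Restricting to a typical local section of this submersion, we see that $\sigma$ coincides a.e. near $y$ with a smooth metric.
\end{proof}

We can now complete the proof of Theorem \ref{main}. Let $\P_x$ be the set of isometries $p:V\to(T_xM,\sigma_x)$ such that $p\,b\,p^{-1}=\rho_x(b)$ for all $b\in\B$. It contains $C(x)$ for a.e. $x$, and so by compactness it is nonempty for all $x$. In a local smooth orthonormal frame, $\rho$ is thus a smooth map into one compact orbit of $O(V)$, whose stabilizer is $Z$. Hence $\P$ is a smooth principal $Z$-bundle. For $p\in\P_x$, \eqref{equiv} gives $\hat\gamma(p)=\K(\gamma,x)\,p$. This frame lies in $\P$, since $\K$ preserves $\sigma$ and intertwines $\rho$. \qed

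%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorem \ref{classification} and Corollary \ref{one-dim}}\label{proof class}

\subsection{Proof of Theorem \ref{classification}}
The maps $\hat\gamma$ define an action on $\P$ which commutes with $Z$. Compact Lie groups satisfy the descending chain condition. So we may replace $\P$ by a smooth invariant principal subbundle whose structure group, again denoted by $Z$, is minimal. Let $\z$ be the Lie algebra of $Z$, and let $\theta$ be the canonical $V$-valued one-form on $\P$. Then $\hat\gamma^*\theta=\pi(\gamma)\theta$.

We choose a connection by the classical normalization of torsion. The torsion of a principal connection $\omega$ is the function $T:\P\to\Lambda^2V^*\otimes V$ defined by $d\theta+\omega\wedge\theta=T(\theta,\theta)$. Changing $\omega$ changes $T$ by an element of the image of
$$\partial:V^*\otimes\z\to\Lambda^2V^*\otimes V,\qquad\partial\phi(v,w)=\phi(v)w-\phi(w)v.$$
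The map $\partial$ is injective because $\z\subset\mathfrak{so}(V)$, and it is equivariant under $\pi(G)Z$. This group is closed under transposition, so the orthogonal complement $\mathcal C$ of the image of $\partial$ is invariant. Hence there is a unique smooth principal connection $\omega$ with torsion in $\mathcal C$. Since $\pi(\gamma)$ commutes with $\z$, the connection $\hat\gamma^*\omega$ has torsion $\pi(\gamma)^{-1}\cdot(T\circ\hat\gamma)$, which also lies in $\mathcal C$. Therefore $\hat\gamma^*\omega=\omega$.

The pair $\Theta=(\theta,\omega)$ is a coframe on $\P$ with values in $\mathfrak h=V\oplus\z$. Its structure function $\mathbf c:\P\to\Lambda^2\mathfrak h^*\otimes\mathfrak h$, defined by $d\Theta=\mathbf c(\Theta,\Theta)$, is $Z$-equivariant and satisfies $\mathbf c(\hat\gamma p)=\pi(\gamma)\cdot\mathbf c(p)$. As $\P$ is compact, the values of $\mathbf c$ have bounded $\Gamma$-orbits. So $\Gamma$ preserves an inner product on their span. By the Borel density theorem, $G$ preserves this span and this inner product. Being simple and noncompact, $G$ acts trivially there. Thus $\mathbf c\circ\hat\gamma=\mathbf c$.

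By ergodicity and continuity, $\mathbf c$ takes values in one $Z$-orbit. A level set of $\mathbf c$ is then a smooth invariant principal subbundle of $\P$. By minimality, $\mathbf c$ is constant.

Consequently, the vector fields on which $\Theta$ is constant form a Lie algebra. They are complete and span every tangent space. Let $\P_0$ be a connected component of $\P$. The corresponding simply connected Lie group $H$ acts transitively on $\P_0$ with discrete stabilizers. So $\P_0=H/\Lambda$, where $\Lambda$ is a cocompact lattice. A diffeomorphism of $\P_0$ which transforms $\Theta$ by a constant linear map normalizes this Lie algebra of vector fields, and hence is affine.

In particular, the stabilizer $K$ of $\P_0$ in $Z$ acts freely by affine maps, and $M=K\backslash H/\Lambda$. For each $\gamma\in\Gamma$ there is $z\in Z$ such that $p\mapsto\hat\gamma(p)z$ preserves $\P_0$. This map transforms $\Theta$ by a constant linear map, normalizes $K$, and covers $\gamma$. Thus the action is affine. \qed

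\subsection{Proof of Corollary \ref{one-dim}}
If $\dim E^c=1$, we can take $\beta$ and $\hat\beta$ arbitrarily close to $\|Df|_{E^c}\|$. Then $\hat\beta/\beta$ is close to $1$, and so $f$ is center bunched. Theorem \ref{classification} applies. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
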